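\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{{\mathbb D}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Hol}{\operatorname{Hol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
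\newcommand{\vp}{\varphi}
\renewcommand{\qedsymbol}{$\blacksquare$}

\title[The Nevanlinna class of the polydisk]
{Boundary values and interpolating sequences for the Nevanlinna class of the polydisk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every function in the Nevanlinna class of the polydisk has an
unrestricted non-tangential limit at almost every point of the distinguished
boundary. This removes the additional logarithmic hypothesis from Zygmund's
theorem of 1949. The result comes from a weak-type estimate for the
non-tangential maximal function of $\log^+|f|$, an estimate which is false for
positive multiply harmonic functions. We deduce geometric necessary conditions
for free interpolation in the Nevanlinna class in several variables.
\end{abstract}

\maketitle

\section{Introduction and basic definitions}\label{intro}

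Let $\D$ be the unit disk, $\T$ its boundary and $\sigma$ the normalised
Lebesgue measure on $\T^n$. The \emph{Nevanlinna class} of the polydisk is
\[
 N(\D^n)=\Bigl\{f\in\Hol(\D^n):\ \|f\|_N:=\sup_{r<1}\int_{\T^n}
 \log^+|f(r\zeta)|\,d\sigma(\zeta)<\infty\Bigr\}.
\]
Given $\alpha>1$ and $\zeta\in\T^n$, consider the product of Stolz angles
\[
 \Gamma(\zeta)=\Gamma_\alpha(\zeta)=\{z\in\D^n:\ |z_i-\zeta_i|\le\alpha(1-|z_i|),
 \ i=1,\dots,n\},
\]
and for $u\ge0$ on $\D^n$ set $Mu(\zeta)=\sup_{\Gamma(\zeta)}u$.

\begin{definition*}
A function $f$ has an \emph{unrestricted non-tangential limit} at $\zeta$ if,
for every $\alpha$, it has a finite limit as $z\to\zeta$ in
$\Gamma_\alpha(\zeta)$. One speaks of a \emph{restricted} limit when the
quotients $(1-|z_i|)/(1-|z_j|)$ are also required to stay bounded.
\end{definition*}

In one variable, $\log^+|f|$ is dominated by the Poisson integral of a finite
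measure, so that $M\log^+|f|$ belongs to weak $L^1$. This fact underlies the
geometry of interpolation in $N(\D)$. Hartmann, Massaneda and Nicolau
\cite{HMN} characterised the free interpolating sequences by the existence of
a harmonic majorant, and deduced that a maximal function attached to the
sequence must be in weak $L^1$; see also their work with Thomas \cite{HMNT}.

For $n\ge2$ this route is closed. The function $\log^+|f|$ still has an
$n$-harmonic majorant, that is, one which is harmonic in each variable.
However, by an example of Saks \cite{Saks}, the Poisson integral $P[g]$ of a
positive $g\in L^1(\T^n)$ can satisfy $MP[g]=\infty$ almost everywhere. The
maximal theorem of Jessen, Marcinkiewicz and Zygmund \cite{JMZ} requires
$g\in L(\log L)^{n-1}$. Accordingly, Zygmund \cite{Zy49} obtained restricted
limits almost everywhere for all $f\in N(\D^n)$, but unrestricted limits only
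under the stronger assumption
\begin{equation}\label{zyg}
 \sup_{r<1}\int_{\T^n}\log^+|f(r\zeta)|\,
 \bigl(\log^+\log^+|f(r\zeta)|\bigr)^{n-1}d\sigma(\zeta)<\infty;
\end{equation}
see also \cite{CZ} and \cite[Chapter XVII]{Zy59}. The question whether
\eqref{zyg} can be replaced by $f\in N(\D^n)$ goes back to these works. To our
knowledge it has remained open for every $n\ge2$.

We answer it by showing that holomorphic functions behave much better than
their majorants.

\begin{theorem}\label{thmmax}
Let $n\ge1$, $\alpha>1$ and $\beta=(n-1)(n+4)/2$. There is $C=C(n,\alpha)$ such
that, for all $f\in N(\D^n)$ and $x>0$,
\begin{equation}\label{weak}
 \sigma\bigl(\{M\log^+|f|>x\}\bigr)\le C\,\frac{\log^\beta(e+x)}{x}\,\|f\|_N .
\end{equation}
\end{theorem}

\begin{theorem}\label{thmfatou}
Every $f\in N(\D^n)$ has an unrestricted non-tangential limit at almost every
point of $\T^n$.
\end{theorem}

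We have not tried to optimise $\beta$. Theorem \ref{thmfatou} shows in
particular that iterated non-tangential limits agree almost everywhere with
the radial limit, whatever the order of iteration. For the Smirnov class this
is due to Davis \cite{Da}.

Let us turn to the consequences for interpolation.

\begin{definition*}
A discrete sequence $\Lambda\subset\D^n$ is \emph{free interpolating}, written
$\Lambda\in\Int N(\D^n)$, if every bounded function on $\Lambda$ is the
restriction of a function in $N(\D^n)$.
\end{definition*}

Let $d(z,w)=\max_i|z_i-w_i|/|1-\overline{w}_iz_i|$ and
$D_\lambda=\{z:d(z,\lambda)<1/2\}$. In place of the Blaschke product used in
\cite{HMN} we take the local quantity
\[
 \delta_\lambda=\sup\bigl\{|g(\lambda)|:\ g\in\Hol(D_\lambda),\ |g|\le1,\
 g=0\text{ on }(\Lambda\cap D_\lambda)\setminus\{\lambda\}\bigr\},
\]
and we put $M_\Lambda(\zeta)=\sup_{\lambda\in\Lambda\cap\Gamma(\zeta)}
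\log(1/\delta_\lambda)$, with $\sup\emptyset=0$.

\begin{corollary}\label{corint}
Let $\Lambda\in\Int N(\D^n)$.
\begin{itemize}
\item[(a)] $\sigma(\{M_\Lambda>x\})=O(x^{-1}\log^\beta x)$ as $x\to\infty$.
\item[(b)] For almost every $\zeta$, the set $\Lambda\cap\Gamma(\zeta)$ does
not accumulate at $\zeta$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) We use the selection argument of \cite{HMN}. Split the products of dyadic
Whitney squares into finitely many families, so that distinct members of one
family are at $d$-distance at least $1/2$. In each product meeting $\Lambda$
select a point of $\Lambda$ where $\delta_\lambda$ is smallest. Let
$f_i\in N(\D^n)$ equal $1$ at the selected points of the $i$-th family and $0$
on the rest of $\Lambda$. At such a point,
$1/\delta_\lambda\le\sup_{D_\lambda}|f_i|$. Hence
$M_\Lambda\le\max_iM\log^+|f_i|$, with a larger aperture on the right, and
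\eqref{weak} applies.

(b) Attach independent random signs to the points of $\Lambda$. If
$\Lambda\cap\Gamma(\zeta)$ accumulates at $\zeta$, then almost surely the signs
have no limit at $\zeta$ along this set. By Fubini's theorem one choice of
signs works for almost all such $\zeta$. Interpolate it and apply Theorem
\ref{thmfatou}.
\end{proof}

Both theorems come from a statement in two variables. It says that a majorant
which is too large on the topological boundary $\partial\D^2$ can be halved
inside, even when nothing is assumed at the points where the majorant exceeds
a given level $h$.

\begin{proposition}\label{halving}
The following holds for all $x$ larger than an absolute constant. Put
$\ell=\log x$ and $L=\ell^{0.98}$, and let $1/x\le\eps\le1$ and $h>0$. Let $f$
be holomorphic near $\overline\D^2$ and $u=\log^+|f|$. Let $H$ be $2$-harmonic
and continuous on $\overline\D^2$, with $x\le H\le x^3$. Assume that
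\[
 u\le\eps H\ \text{ on }\{H\le h\},\qquad
 u\le\frac{\eps}{10}H\ \text{ on }\{H\le h\}\cap\partial\D^2 .
\]
Then $u\le\eps H/2$ on $\{H\le he^{-L}\}$.
\end{proposition}

What matters is that $L$ is a power of $\ell$ smaller than one, so that the
proposition can be applied many times.

In Section \ref{secmain} we derive the two theorems from Proposition
\ref{halving}. The other sections prove the proposition, using two independent
Brownian motions as in the $H^p$ theory of the bidisk \cite{GS}. In Section
\ref{secmixed} we show that a small component of type $\Re(\overline zw)$ in a
majorant of $\log|f|$ forces that majorant to be strict. The argument uses the
phase of $f$, and not only its modulus. In Section \ref{secchain} we add up
these small gains along a random path. In Section \ref{sechalving} an entropy
count shows that $H$ is often close to a product of functions of one variable,
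and such a product has the required component.

\section{Proof of the main theorems}\label{secmain}

\begin{proof}[Proof of Theorem \ref{thmmax}]
By dilation and Fatou's lemma we may assume that $f$ is holomorphic near
$\overline\D^n$. Then $u=\log^+|f|$ and $Mu$ are continuous, and
$\|f\|_N=\int u\,d\sigma$. For $n=1$, \eqref{weak} is the weak-type inequality
for Poisson integrals. Let $n\ge2$ and assume the result in $n-1$ variables,
with exponent $\beta'=\beta-n-1$.

For $i=1,2$, let $M_iu(\zeta)$ be the maximal function taken in all variables
except $z_i$, which is kept equal to $\zeta_i$. The set
$\{\zeta:z\in\Gamma(\zeta)\}$ has harmonic measure at least $c=c(n,\alpha)>0$
at $z$, and the same is true in $n-1$ variables. Let $x$ be large,
$\ell=\log x$ and $\delta=\ell^{-n-1}$. Define
\[
 g_1=\min\bigl(2(Mu-x^2)_+,\,2x^2\bigr),\qquad
 g_2=\sum_{i=1}^2\min\bigl((M_iu-1)_+,\,2x^2\bigr),
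\]
\[
 g=c^{-1}(g_1+\delta^{-1}g_2),\qquad H=x+P[g].
\]
The function $H$ is continuous on $\overline\D^n$, and $x\le H\le x^3$. By the
choice of $c$,
\begin{equation}\label{faces}
 \min(u,2x^2)\le1+c^{-1}P[g_2]\le\delta H\qquad
 \text{if }|z_1|=1\text{ or }|z_2|=1,
\end{equation}
and $H(z)\ge2x^2$ whenever $z\in\D^n$ and $u(z)\ge2x^2$. Fix
$z_2,\dots,z_n\in\D$ and apply the maximum principle to $u-H$ on the open set
$\{z_1\in\D:u<2x^2\}$. This gives $\min(u,2x^2)\le H$ on $\D^n$, and then on
its closure.

Thus $u\le H$ on $\{H\le x^2\}$, and $u\le\delta H$ on the part of this set
lying in the faces \eqref{faces}. For fixed $z_3,\dots,z_n\in\D$, apply
Proposition \ref{halving} with $\eps=2^{-k}$ and $h=x^2e^{-kL}$, for
$k=0,1,\dots$, as long as $\eps\ge10\delta$. There are $O(\log\ell)$ steps,
and $L\log\ell=o(\ell)$. For large $x$ we obtain
\[
 u\le10\delta H\quad\text{on }\{H\le x^{3/2}\}.
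\]
Consequently $u(z)>x$ implies $P[g](z)>x/(20\delta)$.

Iterating the Hardy--Littlewood theorem, we see that $g\mapsto MP[g]$ has norm
at most $C(p-1)^{-n}$ on $L^p(\T^n)$ for $1<p\le2$. Take $p=1+1/\ell$. Since
$g\le x^3$, we have $g^p\le e^3g$, and Chebyshev's inequality gives
\[
 \Phi(x):=x\,\sigma(\{Mu>x\})\le C\ell^n\delta\,\|g\|_1 .
\]
Here $\|g_1\|_1\le2\Phi(x^2)$. By the induction hypothesis and Fubini's
theorem,
\[
 \|g_2\|_1\le C\|f\|_N\int_1^{2x^2+1}\frac{\log^{\beta'}(e+y)}{y}\,dy
 \le C\ell^{\beta'+1}\|f\|_N .
\]
Therefore, with $C_1=C_1(n,\alpha)$ and for all $x\ge x_0=x_0(n,\alpha)$,
\[
 \Phi(x)\le\frac{C_1}{\log x}\,\Phi(x^2)+C_1(\log x)^\beta\|f\|_N .
\]
Enlarge $x_0$ so that $\log x_0\ge2^{\beta+1}C_1$. The supremum of
$\Phi(x)/(\log x)^\beta$ over $x\ge x_0$ is finite because $u$ is bounded. By
the last inequality it is at most $2C_1\|f\|_N$. This proves \eqref{weak} for
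$x\ge x_0$. For $x<x_0$, apply the estimate at level $x_0$ to $f^k$ with
$k=\lceil x_0/x\rceil$.
\end{proof}

The passage to limits uses Calder\'on's local Fatou theorem \cite{Ca} (see
also \cite[Chapter XVII]{Zy59}), in the following form.

\begin{theorem*}
Let $f$ be $n$-harmonic in $\D^n$ and let $E\subset\T^n$ be measurable. If $f$
is bounded on $\Gamma_\alpha(\zeta)$ for each $\zeta\in E$ and each $\alpha$,
then $f$ has an unrestricted non-tangential limit at almost every point of $E$.
\end{theorem*}

\begin{proof}[Proof of Theorem \ref{thmfatou}]
Letting $x\to\infty$ in \eqref{weak}, for $\alpha=2,3,\dots$, shows that
Calder\'on's theorem applies with a set $E$ of full measure.
\end{proof}

\section{The mixed part of a majorant}\label{secmixed}

We work on the product of two probability spaces, carrying complex Brownian
motions $B^1$ and $B^2$ with their completed natural filtrations $(\cA_s)$ and
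$(\cB_t)$. Integration over the $i$-th factor is written $\E_i$.

We need a few facts on analytic martingales; see Varopoulos \cite{Va}. Let
$\cH_i$ be the set of bounded random variables of the form
$c+\int_0^\infty a\,dB^i$, with $a$ predictable and square integrable. By
It\^o's formula, $\cH_i$ is an algebra on which $\E_i$ is multiplicative. A
real square integrable $\vp$ on the $i$-th factor can be written
$\vp=\E_i\vp+\Re\int a\,dB^i$. Its conjugate $C_i\vp=\Im\int a\,dB^i$
satisfies $\|C_i\vp\|_2\le\|\vp\|_2$. If $\vp$ is bounded, then
\begin{equation}\label{outer}
 \exp(\vp+\mathrm iC_i\vp)\in\cH_i,\qquad
 \E_i\exp(\vp+\mathrm iC_i\vp)=\exp(\E_i\vp).
\end{equation}
If $\xi\in\cH_i$ has mean zero, then $\E_i[(\vp+\mathrm iC_i\vp)\xi]=0$, whence
\begin{equation}\label{conj}
 \E_i[\xi\,C_i\vp]=\mathrm i\,\E_i[\xi\vp],\qquad
 \E_i[\overline\xi\,C_i\vp]=-\mathrm i\,\E_i[\overline\xi\vp].
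\end{equation}

By a \emph{time} we mean a pair $p=(s,t)$, where $s$ is a stopping time of
$(\cA_s)$ and $t$ one of $(\cB_t)$, both with values in $[0,\infty]$. Times are
ordered coordinatewise, and $\cF_p=\cA_s\otimes\cB_t$. For
$p=(s,t)\le q=(s',t')$ let
\[
 \Delta_{p,q}\vp=\E[\vp|\cF_{(s',t')}]-\E[\vp|\cF_{(s',t)}]
 -\E[\vp|\cF_{(s,t')}]+\E[\vp|\cF_{(s,t)}].
\]
This is an orthogonal projection in $L^2$. An \emph{analytic increment} on
$[s,s']$ is an $\cA_{s'}$-measurable $\xi\in\cH_1$ with $|\xi|\le1$ and
$\E[\xi|\cA_s]=0$. The definition in the second factor is the same.

Let $f$ be holomorphic near $\overline\D^2$, and let $z_s$, $w_t$ be the two
Brownian motions, started at given points of $\D$ and stopped on $\T$. In this
section and the next we fix a time $(S,T)$ and a number $A>0$, and put
\[
 F_{s,t}=f(z_{s\wedge S},w_{t\wedge T}),\qquad
 V_{s,t}=\begin{cases}
 A+1&\text{if }|F|\ge e^A\text{ somewhere on }[0,s]\times[0,t],\\
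 \log^+|F_{s,t}|&\text{otherwise.}\end{cases}
\]
We abbreviate $V_0=V_{0,0}$ and $V_\infty=V_{\infty,\infty}$. Note that
$0\le V\le A+1$ and
\begin{equation}\label{subm}
 V_p\le\E[V_q|\cF_p]\qquad\text{for }p\le q .
\end{equation}
Indeed, it is enough to move one coordinate. If $V_p=A+1$, then $V_q=A+1$.
Otherwise stop that coordinate when $|F|$ reaches $e^A$, and use the
subharmonicity of $\log^+|f|$.

\begin{lemma}\label{cell}
Let $p=(s,t)\le q=(s',t')$ be times, and let $\xi$, $\eta$ be analytic
increments on $[s,s']$ and $[t,t']$. Let $\vp\ge V_q$ be bounded and
$\cF_q$-measurable, and $m=\Delta_{p,q}\vp$. Then
\[
 \bigl|\E[m\,\overline\xi\eta\,|\cF_p]\bigr|\le
 4\bigl(\E[\vp|\cF_p]-V_p\bigr)+2\,\E[m^2|\cF_p].
\]
\end{lemma}

The proof compares two outer factorisations, one in each variable. Outer
functions in a single variable also play a part in the work of Kislyakov and
Xu \cite{KX} on the bidisk.

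\begin{proof}
Put $\chi=\overline\xi\eta$. Where $s$ or $t$ is infinite, $\chi=0$ and
\eqref{subm} suffices. Elsewhere we condition on $\cF_p$ and use the strong
Markov property. All expectations and conjugates now refer to the two
independent motions after $s$ and $t$. Let $D=\E\vp-V_p\ge0$, and note that
$\E\chi=0$ and $\E[m\chi]=\E[\vp\chi]$.

If $V_p=0$ or $V_p=A+1$, then $\vp\ge V_p$, so that
$|\E[\vp\chi]|=|\E[(\vp-V_p)\chi]|\le D$. In the remaining case we may assume,
after a rotation, that $F_p=e^{V_p}<e^A$.

We travel from $p$ to $q$ along two sides of the rectangle, and stop as soon as
$|F|=e^A$. Let $F^{(1)}$ be the final value of $F$ when the second coordinate
moves first, and $F^{(2)}$ the final value when the first coordinate moves
first. For each fixed second path $F^{(1)}\in\cH_1$. Moreover,
$\E_1F^{(1)}$ belongs to $\cH_2$ and has mean $F_p$. The symmetric statements
hold for $F^{(2)}$.

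Let $E$ be the event that $|F|\ge e^A$ somewhere on $[s,s']\times[t,t']$. Off
$E$ we have $F^{(1)}=F^{(2)}=F_q$ and $|F_q|\le e^\vp$. On $E$ we have
$|F^{(j)}|\le e^A\le e^{\vp-1}$ for $j=1,2$.

Write $\vp=\E\vp+\vp_1+\vp_2+m$, where $\vp_j$ has mean zero and depends only
on the $j$-th path, while $\E_1m=\E_2m=0$. Set
\[
 G_j=F^{(j)}\exp\bigl(-\vp-\mathrm iC_1\vp_1-\mathrm iC_2\vp_2
 -\mathrm iC_jm\bigr),\qquad j=1,2 .
\]
Then $|G_j|\le1$, and $G_j\in\cH_j$ when the other path is fixed. Applying
\eqref{outer} in one variable and then in the other, we find $\E G_j=e^{-D}$.
Since $|G_1|\le1/e$ on $E$, it follows that
\begin{equation}\label{near1}
 \E(1-\Re G_1)\le D,\qquad\E|1-G_1|^2\le2D,\qquad\PP(E)\le2D .
\end{equation}
Off $E$ we have $G_2=G_1e^{\mathrm i\theta}$, where $\theta=C_1m-C_2m$ and
$\|\theta\|_2\le2\|m\|_2$. Hence
\[
 |G_2-G_1-\mathrm i\theta|\le2\cdot\one_E+|e^{\mathrm i\theta}-1-\mathrm i\theta|
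 +|1-G_1||\theta|\le2\cdot\one_E+\theta^2+\tfrac12|1-G_1|^2,
\]
and \eqref{near1} yields
\begin{equation}\label{phase}
 \E|G_2-G_1-\mathrm i\theta|\le5D+4\,\E m^2 .
\end{equation}

We now integrate against $\chi$. Analyticity gives $\E[G_2\chi]=0$ and
$\E[G_1\overline\chi]=0$. By the second identity,
\[
 |\E[G_1\chi]|=|\E[(G_1+\overline{G_1}-2)\chi]|\le2D .
\]
Finally, $\E[\theta\chi]=-2\mathrm i\,\E[m\chi]$ by \eqref{conj}. Together with
\eqref{phase}, these relations give $2|\E[m\chi]|\le7D+4\,\E m^2$.
\end{proof}

\section{Random chains}\label{secchain}

Lemma \ref{cell} is useful only when $m$ is small. We therefore cut both time
axes into $K=2^\nu$ pieces and apply it along a chain of cells. A \emph{cell}
is a pair $(j,k)$ of integers in $[0,K)$, and $j$ is its column. A
\emph{chain} is a set of cells that increase strictly in both coordinates. In
this section $o(1)$ refers to $\nu\to\infty$ and is uniform in all other data.

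The gain made in one cell changes the majorant in the earlier cells. To keep
this effect small, we use a chain whose earlier part is hard to predict from
its later part. Unpredictable paths were introduced by Benjamini, Pemantle and
Peres \cite{BPP}, and were used to hide a weak signal in \cite{ACHZ}. The
construction below adapts that of H\"aggstr\"om and Mossel \cite{HM}. We allow
a larger perturbation at each scale and discard the few columns where
monotonicity fails.

\begin{lemma}\label{chain}
Let $\omega(d)=2\nu^{0.55}/d$. There are a random chain $\gamma$ and
$\sigma$-algebras $\cG_0,\dots,\cG_{K-1}$ with the following properties.
\begin{itemize}
\item[(a)] The part of $\gamma$ in the columns $\ge j$ is $\cG_j$-measurable.
\item[(b)] $\PP((j,k)\in\gamma\,|\,\cG_{j'})\le\omega(j'-j)$ for $j<j'$.
\item[(c)] The numbers $\pi_c=\PP(c\in\gamma)$ satisfy $\pi_c\le1/(5K)$ and
$\sum_c\bigl(\frac1{5K}-\pi_c\bigr)^2=o(1)$.
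\end{itemize}
\end{lemma}

\begin{proof}
Take independent variables $y$, uniform on $[0,5K]$, and $e_I$, uniform on
$[-1,1]$, where $I$ runs through the dyadic intervals of $\{0,\dots,K-1\}$. Put
\[
 v_i=\nu^{-0.55}\sum_{I\ni i}e_I,\qquad
 y_j=y-\sum_{j\le i<K}(2+v_i)\quad(0\le j\le K).
\]
Call $j<K$ \emph{regular} if $y_{j'}-y_j\ge j'-j$ for all $j<j'\le K$. Let
$\gamma$ consist of the pairs $(j,\lfloor y_j\rfloor)$ with $j$ regular and
$0\le y_j<K$. It is a chain. Property (a) holds if $\cG_j$ is generated by $y$
and by those $e_I$ for which $I$ meets $[j,K)$.

The interval $[j,j')$ contains a dyadic $I$ with $|I|\ge(j'-j)/4$. Given all
the variables except this $e_I$, the variable $y_j$ is uniform on an interval
of length $2\nu^{-0.55}|I|$. This proves (b).

Given the $v_i$, each $y_j$ is uniform on an interval of length $5K$, so
$\pi_c\le1/(5K)$. Let $\Sigma=\sum_i|v_i|$. By orthogonality,
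$\E\Sigma\le K\nu^{-0.55}\sqrt{\nu+1}=o(K)$. Every irregular $j$ is the left
end of an interval on which the sum of the $|v_i|$ exceeds the length. Choosing
such intervals successively from the left, we cover the irregular columns by
disjoint ones. Hence there are at most $\Sigma$ irregular columns.

If $\Sigma\le K$ and $j$ is regular, then $0\le y-y_j\le3K$, so that, given the
$v_i$, the event $0\le y_j<K$ has probability $1/5$. Thus
$\sum_c\pi_c\ge(K-\E\Sigma)/5$, and
\[
 \sum_c\Bigl(\frac1{5K}-\pi_c\Bigr)^2\le
 \frac1{5K}\Bigl(\frac K5-\sum_c\pi_c\Bigr)=o(1).\qedhere
\]
\end{proof}

\begin{proposition}\label{gain}
Let $\nu$ be large and $K=2^\nu\ge(A+1)^2$. Let $0=s_0\le\dots\le s_K$ and
$0=t_0\le\dots\le t_K$ be stopping times of the first and second motion. Let
$\xi_j$, $\eta_k$ be analytic increments on $[s_j,s_{j+1}]$ and
$[t_k,t_{k+1}]$, and set
\[
 \Theta=\frac1K\sum_{j,k}\Re(\overline\xi_j\eta_k).
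\]
Then
\[
 \E[V_\infty\Theta]\le5\nu^{4/5}\,(\E V_\infty-V_0)+o(1)\,(A+1).
\]
\end{proposition}

\begin{proof}
Write $\vp=V_\infty$ and $\rho=\nu^{-4/5}$. With $\Omega=\sum_{d=1}^K\omega(d)$
we have $\rho^2\Omega=O(\nu^{-0.05})$. For a cell $c=(j,k)$ let
\[
 c^-=(s_j,t_k),\quad c^+=(s_{j+1},t_{k+1}),\quad\Delta_c=\Delta_{c^-,c^+},\quad
 \psi_c=\Re(\overline\xi_j\eta_k),\quad j(c)=j .
\]
The projections $\Delta_c$ have mutually orthogonal ranges, and
$\Delta_c\psi_c=\psi_c$.

Fix a chain $\gamma$. Starting from its last cell and going backwards, define
\begin{gather*}
 \vp_c=\E\Bigl[\vp-\sum_{c'\in\gamma,\,c'>c}g_{c'}\Bigm|\cF_{c^+}\Bigr],
 \qquad m_c=\Delta_c\vp_c,\\
 g_c=\rho\,\bigl(\E[m_c\psi_c-2m_c^2\,|\,\cF_{c^-}]\bigr)_+ .
\end{gather*}
These functions are bounded. They depend on $\gamma$ only through its part in
the columns $\ge j(c)$, and
\begin{equation}\label{lip}
 \|g_c\|_2\le\rho\|m_c\|_2 .
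\end{equation}

For the last cell, $V_{c^+}\le\vp_c$ by \eqref{subm}. Whenever this inequality
holds, Lemma \ref{cell} and $\rho\le1/4$ give
$V_{c^-}\le\E[\vp_c|\cF_{c^-}]-g_c$. By \eqref{subm}, the inequality
$V_{c^+}\le\vp_c$ then passes to the preceding cell of $\gamma$. On reaching
the origin we get
\begin{equation}\label{total}
 \E\vp-V_0\ge\sum_{c\in\gamma}\E g_c
 \ge\rho\sum_{c\in\gamma}\bigl(\E[m_c\psi_c]-2\|m_c\|_2^2\bigr).
\end{equation}

Now let $\gamma$ be the chain of Lemma \ref{chain}, defined on a separate
probability space with expectation $\E_\gamma$. Write
\[
 m_c=\Delta_c\vp-r_c,\qquad r_c=\sum_{c'\in\gamma,\,c'>c}\Delta_cg_{c'},\qquad
 \mathcal E=\E_\gamma\sum_{c\in\gamma}\|m_c\|_2^2<\infty .
\]
A chain has at most one cell in each column, so the Cauchy--Schwarz inequality
gives
\[
 \|r_c\|_2^2\le\Omega\sum_{c'\in\gamma,\,c'>c}
 \frac{\|\Delta_cg_{c'}\|_2^2}{\omega(j(c')-j(c))}.
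\]
Sum over $c\in\gamma$ and take $\E_\gamma$. In the terms containing $c'$,
condition on $\cG_{j(c')}$. This fixes the event $c'\in\gamma$ and the function
$g_{c'}$. By Lemma \ref{chain}(b), the conditional probability of $c\in\gamma$
is at most the denominator. Using orthogonality and \eqref{lip},
\begin{equation}\label{feedback}
 \E_\gamma\sum_{c\in\gamma}\|r_c\|_2^2
 \le\Omega\,\E_\gamma\sum_{c'\in\gamma}\ \sum_{\text{all }c}\|\Delta_cg_{c'}\|_2^2
 \le\rho^2\Omega\,\mathcal E .
\end{equation}
On the other hand,
$\E_\gamma\sum_{c\in\gamma}\|\Delta_c\vp\|_2^2\le\|\vp\|_2^2/(5K)$. Hence
$\mathcal E\le2\|\vp\|_2^2/(5K)+2\rho^2\Omega\,\mathcal E$. For large $\nu$
this and \eqref{feedback} imply
\[
 \mathcal E\le\frac{\|\vp\|_2^2}K\le\frac{A+1}{\sqrt K},\qquad
 \E_\gamma\sum_{c\in\gamma}\|r_c\|_2\le(K\rho^2\Omega\,\mathcal E)^{1/2}
 =o(1)(A+1).
\]
Averaging \eqref{total} therefore gives
\[
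 \rho^{-1}(\E\vp-V_0)\ge\sum_c\pi_c\,\E[\vp\psi_c]-o(1)(A+1).
\]
Since $\sum_c|\E[\vp\psi_c]|^2\le\|\vp\|_2^2$, Lemma \ref{chain}(c) allows us
to replace $\pi_c$ by $1/(5K)$. The sum then becomes $\E[\vp\Theta]/5$.
\end{proof}

\section{Proof of Proposition \ref{halving}}\label{sechalving}

We keep the notation and the hypotheses of the proposition. Constants are
absolute, and $o(1)$ now refers to $x\to\infty$.

We first remove the region where $u$ is not controlled. Define
\[
 \Psi=\begin{cases}\max\bigl(u,\eps(2H-h)\bigr)&\text{where }H\le h,\\
 \eps(2H-h)&\text{where }H\ge h,\end{cases}
 \qquad\qquad r=\frac{\Psi}{\eps H}.
\]
The two formulas agree where $H=h$, so $\Psi$ is continuous and subharmonic in
each variable. We have $0\le r\le2$. On $\{H\le h/2\}$ we have $\Psi=u$ and
$r\le1$, and $r\le1/10$ at the points of this set that lie in $\partial\D^2$.
We must prove that $r\le1/2$ on $\{H\le he^{-L}\}$.

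The next lemma applies when $H$ varies appreciably in both variables. It says
that either $H$ is not close to a product, or $r$ increases on average.

\begin{lemma}\label{block}
Start the two motions at $b=(b_1,b_2)\in\D^2$, where $H(b)\le h/32$ and
$r(b)\ge1/5$. Let $(S,T)$ be a time, and put
\[
 X=\frac{H(z_S,b_2)}{H(b)},\quad Y=\frac{H(b_1,w_T)}{H(b)},\quad
 W=\frac{H(z_S,w_T)}{H(b)},\quad r'=r(z_S,w_T).
\]
Assume that $X,Y\le2$, and that each equals $2$ with probability at least
$1/8$. Then the non-negative numbers
\[
 I=\E\Bigl[W\log\frac W{XY}\Bigr],\qquad G=\E[Wr'^2]-r(b)^2
\]
satisfy $I+G\ge c_0\ell^{-4/5}$, for an absolute $c_0>0$ and all large $x$.
\end{lemma}

\begin{proof}
Both $W$ and $XY$ have mean one, so $I\ge0$. The number $D=\E[Wr']-r(b)$ is
non-negative because $\Psi$ is subharmonic in each variable, and
\begin{equation}\label{G}
 G=\E[W(r'-r(b))^2]+2r(b)D .
\end{equation}
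Suppose that $I+G<c_0\ell^{-4/5}$, where $c_0\le1$.

The function $W\log(W/XY)-W+XY$ is non-negative and has mean $I$. Since
$XY\le4$, it is bounded below by a constant multiple of $W\log W$ on
$\{W>8\}$. We use Cairoli's inequality \cite{Cai}, which follows by applying
Doob's inequalities in each variable:
\[
 \PP\Bigl(\sup_{s,t}\E[\phi\,|\cF_{(s,t)}]>1\Bigr)\le
 C\,\E[\phi\log(e+\phi)],\qquad\phi\ge0 .
\]
Taking $\phi=W\one_{\{W>8\}}$, we see that the event
\[
 E=\{H(z_s,w_t)>16H(b)\text{ for some }s\le S,\ t\le T\}
\]
has probability at most $CI$.

Let $\kappa=\eps H(b)\in[1,x^3]$, and form $V$ as in Section \ref{secmixed}
with $A=17\kappa$. Off $E$ we have $\Psi=u\le16\kappa$ on the whole rectangle.
Thus $V_0=\kappa r(b)$, $V_\infty=\kappa Wr'$ off $E$, and always
$V_\infty\le18\kappa$. By \eqref{G},
\begin{equation}\label{defect}
 \E V_\infty-V_0\le\kappa\bigl(D+18\PP(E)\bigr)\le C\kappa(I+G).
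\end{equation}
Pinsker's inequality $\E|W-XY|\le\sqrt{2I}$ and \eqref{G} show that
$V_\infty/\kappa-r(b)XY$ has $L^1$ norm at most $\sqrt G+\sqrt{2I}+CI$. This
function is bounded by an absolute constant, so
\begin{equation}\label{product}
 \|V_\infty/\kappa-r(b)XY\|_2=o(1).
\end{equation}

Choose $K=2^\nu\in[x^7,2x^7)$. Then $K\ge(A+1)^2$ and $\nu\le C\ell$. Write
$X=1+\Re Z_\infty$ with $Z_s=\int_0^sa\,dB^1$. Let $s_0=0$, and let $s_{j+1}$
be the first moment after $s_j$ when $|Z-Z_{s_j}|=K^{-1/2}$, or $\infty$ if
there is none. The variables $\xi_j=\sqrt K(Z_{s_{j+1}}-Z_{s_j})$ are analytic
increments. Put $\xi=Z_{s_K}$. By orthogonality,
\[
 1\ge\E|\xi|^2=\frac1K\sum_{j<K}\E|\xi_j|^2\ge\PP(s_K<\infty).
\]
Also $|\xi|\ge1$ on $\{s_K=\infty,\ X=2\}$. Hence $2\E|\xi|^2\ge1/8$. As
$\E\xi=\E\xi^2=0$,
\[
 \E[X\xi]=\E[\xi\Re\xi]=\tfrac12\E|\xi|^2\ge2^{-5}.
\]

Construct $t_k$, $\eta_k$ and $\eta$ from $Y$ in the same way. The function
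$\Theta$ of Proposition \ref{gain} is then $\Re(\overline\xi\eta)$. It
satisfies $\|\Theta\|_2\le1$ and $\E[XY\Theta]\ge2^{-10}$. That proposition,
together with \eqref{defect} and \eqref{product}, gives
\[
 \tfrac15\,2^{-10}\le C\ell^{4/5}(I+G)+o(1)\le Cc_0+o(1).
\]
This is impossible if $c_0$ is small and $x$ is large.
\end{proof}

To use the lemma repeatedly we change the measure. When the motions start at
$a=(a_1,a_2)$, write $H_{s,t}=H(z_s,w_t)$ and
$d\Q=H(a)^{-1}H_{\infty,\infty}\,d\PP$. Under $\Q$, both $r(z_s,w_t)$ and its
square are submartingales in each parameter. For times $(s,t)\le(s',t')$ put
\[
 \cI\bigl([s,s']\times[t,t']\bigr)=
 \E_\Q\log\frac{H_{s',t'}H_{s,t}}{H_{s',t}H_{s,t'}} .
\]
Conditionally on $\cF_{(s,t)}$, this has the form of the number $I$ in Lemma
\ref{block}. Thus $\cI$ is non-negative. It is also additive under
subdivision, hence increasing with the rectangle, and the same holds for its
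conditional version. Since $x\le H\le x^3$, we have $\cI\le4\ell$.

Let $S_0=0$, and let $S_{j+1}$ be the first moment after $S_j$ when
$H(z_s,a_2)/H(z_{S_j},a_2)$ equals $100$ or $1/100$, or $\infty$ if there is
none. Define $T_k$ in the same way from $H(a_1,w_t)$. Set
\[
 J=\lceil\ell^{0.92}\rceil,\qquad\iota(a)=\cI\bigl([0,S_J]\times[0,\infty]\bigr),
\]
with $\iota(a)=0$ for $a\in\partial\D^2$.

\begin{lemma}\label{grid}
If $H(a)\le he^{-L/2}$ and $x$ is large, then $r(a)\le\frac14+6\iota(a)/L$.
\end{lemma}

\begin{proof}
We may assume $a\in\D^2$. Let $U_j$ be the event that the step from $S_j$ to
$S_{j+1}$ ends with the ratio $100$, and let $N_j=\{S_j<\infty\}\setminus U_j$.
By optional stopping, $\PP(U_j|\cA_{S_j})\le1/100$, while the ratio $1/100$ has
$\Q$-probability at most $1/100$. The events $\{S_j<\infty=S_{j+1}\}$ are
disjoint. Therefore
\begin{equation}\label{down}
 \frac1J\sum_{j<J}\Q(N_j)\le\frac1{100}+\frac1J .
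\end{equation}
The same holds for the corresponding events $N'_k$ of the second motion.

For $0\le j,k<J$ let $b=b_{jk}=(z_{S_j},w_{T_k})$ and $\cF=\cF_{(S_j,T_k)}$.
Let $E_{jk}\in\cF$ be the event
\[
 H(b)\le h/32,\qquad r(b)\ge1/5,\qquad
 \Q(N_j|\cF)\le1/2,\qquad\Q(N'_k|\cF)\le1/2 .
\]
We have $r(a)\le\E_\Q r(b)$, where $r\le2$, and $r\le1$ when $H\le h/32$.
Markov's inequality gives
\begin{equation}\label{split}
 r(a)\le\frac15+\Q(E_{jk})+2\Q(N_j)+2\Q(N'_k)+2\Q\bigl(H(b)>h/32\bigr).
\end{equation}

Consider the last term. By the definitions of $\cI$, $S_j$ and $T_k$,
\[
 \E_\Q\log\frac{H(b)}{H(a)}\le(j+k)\log100+\cI\bigl([0,S_j]\times[0,T_k]\bigr)
 \le10J+\iota(a).
\]
The negative part of this logarithm has $\Q$-mean at most $1$, since
$y\log(1/y)\le1$. If $H(b)>h/32$, the logarithm exceeds $L/3$. Hence
\begin{equation}\label{high}
 \Q\bigl(H(b)>h/32\bigr)\le\frac{3(10J+1+\iota(a))}L=\frac{3\iota(a)}L+o(1).
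\end{equation}

It remains to estimate $\Q(E_{jk})$. Condition on $\cF$, and suppose that
$E_{jk}$ occurs. Then $b\in\D^2$, because $r(b)>1/10$. In particular
$S_j<\infty$ and $\Q(U_j|\cF)\ge1/2$. For $s\ge S_j$ let
$X_s=H(z_s,b_2)/H(b)$, and let $S$ be the smaller of $S_{j+1}$ and the first
moment when $X_s=2$. Then
\[
 \frac12\le\E[X_{S_{j+1}}\one_{U_j}|\cF]\le\frac2{100}+2\,\PP(X_S=2|\cF),
\]
so $\PP(X_S=2|\cF)\ge1/8$. Define $T\le T_{k+1}$ in the same way. Given $\cF$,
each of $S$, $T$ is a stopping time of its own motion, and Lemma \ref{block}
applies at $b$.

The numbers $I$ and $G$ can only increase when $(S,T)$ is replaced by
$(S_{j+1},T_{k+1})$. Integrating with respect to $\Q$, we obtain
\[
 c_0\ell^{-4/5}\,\Q(E_{jk})\le\cI\bigl([S_j,S_{j+1}]\times[T_k,T_{k+1}]\bigr)
 +\E_\Q\bigl[r(b_{j+1,k+1})^2-r(b_{jk})^2\bigr].
\]
Sum over $j,k<J$. The first terms add up to at most $4\ell$. The second terms
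telescope along fewer than $2J$ diagonals, and add up to at most $8J$. Thus
\begin{equation}\label{few}
 \frac1{J^2}\sum_{j,k<J}\Q(E_{jk})\le C\,\frac{\ell^{9/5}}{J^2}=o(1).
\end{equation}
Average \eqref{split} over $j,k$, and insert \eqref{down}, \eqref{high} and
\eqref{few}. The result is $r(a)\le0.24+6\iota(a)/L+o(1)$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{halving}]
Let $a\in\D^2$ and $H(a)\le he^{-L}$; points of $\partial\D^2$ are covered by
the hypothesis. Put $R=\lceil\ell^{0.05}\rceil$, and consider the random points
\[
 a^{(i)}=(z_{S_{iJ}},a_2),\qquad0\le i<R .
\]
Since $RJ=o(L)$, they satisfy $H(a^{(i)})\le100^{RJ}H(a)\le he^{-L/2}$. By the
strong Markov property,
\[
 \sum_{i<R}\E_\Q\,\iota(a^{(i)})=
 \sum_{i<R}\cI\bigl([S_{iJ},S_{(i+1)J}]\times[0,\infty]\bigr)\le4\ell .
\]
Moreover $r(a)\le\E_\Q r(a^{(i)})$ for each $i$. Applying Lemma \ref{grid} at
the points $a^{(i)}$ and averaging over $i$, we conclude that
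\[
 r(a)\le\frac14+\frac{24\ell}{RL}\le\frac14+24\ell^{-0.03}\le\frac12
\]
for large $x$.
\end{proof}

\begin{thebibliography}{HMNT04}

\bibitem[ACHZ08]{ACHZ}
{\it E. Arias-Castro, E.J. Cand\`es, H. Helgason \& O. Zeitouni},
Searching for a trail of evidence in a maze,
Ann. Statist. \textbf{36} (2008), 1726--1757.

\bibitem[BPP98]{BPP}
{\it I. Benjamini, R. Pemantle \& Y. Peres},
Unpredictable paths and percolation,
Ann. Probab. \textbf{26} (1998), 1198--1211.

\bibitem[Cai70]{Cai}
{\it R. Cairoli},
Une in\'egalit\'e pour martingales \`a indices multiples et ses applications,
S\'eminaire de Probabilit\'es IV, Lecture Notes in Math. 124, Springer, 1970, 1--27.

\bibitem[Cal50]{Ca}
{\it A.P. Calder\'on},
On the behaviour of harmonic functions at the boundary,
Trans. Amer. Math. Soc. \textbf{68} (1950), 47--54.

\bibitem[CZ50]{CZ}
{\it A.P. Calder\'on \& A. Zygmund},
Note on the boundary values of functions of several complex variables,
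Contributions to Fourier Analysis, Ann. of Math. Studies 25, Princeton, 1950, 145--165.

\bibitem[Da73]{Da}
{\it C.S. Davis},
Iterated limits in $N^*(U^n)$,
Trans. Amer. Math. Soc. \textbf{178} (1973), 139--146.

\bibitem[GS79]{GS}
{\it R.F. Gundy \& E.M. Stein},
$H^p$ theory for the poly-disc,
Proc. Nat. Acad. Sci. U.S.A. \textbf{76} (1979), 1026--1029.

\bibitem[HM98]{HM}
{\it O. H\"aggstr\"om \& E. Mossel},
Nearest-neighbor walks with low predictability profile and percolation in
$2+\epsilon$ dimensions, Ann. Probab. \textbf{26} (1998), 1212--1231.

\bibitem[HMN02]{HMN}
{\it A. Hartmann, X. Massaneda \& A. Nicolau},
Interpolating sequences for the Nevanlinna and Smirnov classes,
arXiv:math/0212185.

\bibitem[HMNT04]{HMNT}
{\it A. Hartmann, X. Massaneda, A. Nicolau \& P.J. Thomas},
Interpolation in the Nevanlinna and Smirnov classes and harmonic majorants,
J. Funct. Anal. \textbf{217} (2004), 1--37.

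\bibitem[JMZ35]{JMZ}
{\it B. Jessen, J. Marcinkiewicz \& A. Zygmund},
Note on the differentiability of multiple integrals,
Fund. Math. \textbf{25} (1935), 217--234.

\bibitem[KX97]{KX}
{\it S.V. Kislyakov \& Q. Xu},
Real interpolation and singular integrals,
St. Petersburg Math. J. \textbf{8} (1997), 593--615.

\bibitem[Sa35]{Saks}
{\it S. Saks},
On the strong derivatives of functions of intervals,
Fund. Math. \textbf{25} (1935), 235--252.

\bibitem[Va80]{Va}
{\it N.Th. Varopoulos},
The Helson--Szeg\H o theorem and $A_p$-functions for Brownian motion and several
variables, J. Funct. Anal. \textbf{39} (1980), 85--121.

\bibitem[Zy49]{Zy49}
{\it A. Zygmund},
On the boundary values of functions of several complex variables, I,
Fund. Math. \textbf{36} (1949), 207--235.

\bibitem[Zy59]{Zy59}
{\it A. Zygmund},
\emph{Trigonometric series}, 2nd ed., Vol. II, Cambridge University Press, 1959.

\end{thebibliography}
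\end{document}
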